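# Parabolic connections of arbitrary formal type: moduli, the Riemann–Hilbert map and the Painlevé property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, symplectic, quasi-projective moduli spaces of stable parabolic connections on curves with any prescribed formal type. Arbitrary ramification, several levels, repeated exponential factors, and resonant or reducible residues are allowed. We identify these spaces analytically with moduli of flagged Stokes data, and prove that the isomonodromy equations are algebraic and have the geometric Painlevé property. For generic weights and complete flags, the Riemann–Hilbert map is a symplectic resolution of its image. This settles two expectations of Inaba and Saito.

## 1. Introduction

### 1.1 Previous results

Inaba and Saito [IS] constructed smooth symplectic moduli spaces of unramified irregular parabolic connections. Their definition fixes the formal type when the exponents are *generic*, meaning that their leading coefficients are distinct. For special exponents their space can contain connections of the wrong formal type, and their deeper variant, which fixes the formal type, is not smooth [IS, Remarks 1.2, 2.3].

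They proved that the Riemann–Hilbert map is an isomorphism for generic, non-resonant, irreducible exponents. They deduced the geometric Painlevé property when, in addition, all singular directions are simple. They expected that simplicity is unnecessary [IS, Remark 6.1]. They also expected that for resonant or reducible residues the map is proper, surjective and bimeromorphic [IS, Remark 6.3].

The best other results known to me are these.

* **Logarithmic poles.** Properness, bimeromorphy and the Painlevé property are proved in [IIS, I1]. Partial flags are treated in [IS2], and the comparison with filtered local systems in [Y].
* **Ramified poles.** Inaba [I2, I3] constructed smooth symplectic moduli spaces and an isomonodromy foliation for *generic ramified* types, leaving the Riemann–Hilbert correspondence open. Inaba and Komyo [IK] recently extended the moduli construction to λ-connections, still for generic ramified types. Bremer and Sage [BS] treat regular parahoric types on trivial bundles over $\mathbb P^1$. The rank two Painlevé families are studied in [PSa].
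* **Analytic and Betti constructions.** Biquard and Boalch [BB] construct unramified moduli spaces analytically. Isomonodromic deformations of individual connections are constructed in [Ma, Mo]. Wild character varieties, their variation in admissible families, and their filtered versions are known for all types [B2, BY, BDR, HS].

### 1.2 Definitions

Let $\pi:\mathcal C\to T$ be a smooth projective family of connected curves of genus $g$ over a smooth connected complex variety. Fix disjoint sections $p_1,\dots,p_n$, with $n\ge1$, and relative local coordinates $z=z_i$ along them. Such coordinates exist Zariski locally on $T$.

A *formal type* $\nu$ of rank $r$ consists of a finite set $A=A_1\sqcup\dots\sqcup A_n$ and, for each $a\in A$, integers $\rho_a,n_a\geq1$ and elements
$$q_a\in z^{-1/\rho_a}\mathcal O(T)[z^{-1/\rho_a}],\qquad \lambda_a\in\mathcal O(T),\qquad \alpha_a\in\mathbb Q\cap[0,1/\rho_a).$$
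We require $\sum_{a\in A_i}\rho_an_a=r$ for each $i$. Let $\tilde A_i$ be the set of pairs $x=(a,\zeta)$ with $a\in A_i$ and $\zeta^{\rho_a}=1$. Put $n_x=n_a$, and obtain $q_x$ from $q_a$ by $z^{1/\rho_a}\mapsto\zeta z^{1/\rho_a}$. We also require:

* **(A1)** For $x,y\in\tilde A_i$, either $q_x=q_y$, and we put $\kappa_{xy}=0$, or the leading term of $q_x-q_y$ is $cz^{-\kappa_{xy}}$ with $c\in\mathcal O(T)^\times$.
* **(A2)** If $q_{(a,\zeta)}=q_{(b,\zeta')}$ in $\tilde A_i$, then $\rho_a=\rho_b$ and $\zeta=\zeta'$, and either $a=b$ or $\alpha_a\ne\alpha_b$.
* **(A3)** $d=-\sum_a n_a\big(\rho_a\lambda_a+(\rho_a-1)/2\big)$ is an integer.

Condition (A1) is the usual admissibility condition and is vacuous when $T$ is a point. Condition (A2) is a normalisation, and (A3) is the Fuchs relation. A *class* $I\subset A_i$ is a maximal set of indices having the same $q_a=:q_I$. We write $\rho_I$ for their common ramification.

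For a ring $R$ over $T$, the local model at $p_i$ is
$$V=\bigoplus_{a\in A_i}R((z^{1/\rho_a}))^{n_a},\qquad \mathfrak g=\operatorname{End}_{R((z))}V .$$
Give $z^k$ in the $a$-th summand the degree $k+\alpha_a$. This defines filtrations $V^{\ge s}$, $\mathfrak g^{\ge s}$ and $\mathfrak g^{>s}$. Let $Q,\Lambda\in\mathfrak g$ act on the $a$-th summand by $q_a,\lambda_a$. Put
$$\vartheta=z\,d/dz,\qquad \delta_0=\vartheta+\vartheta(Q)+\Lambda .$$

**Definition.** A *$\nu$-connection* over $S\to T$ is a parabolic bundle $E$ on $\mathcal C_S$ with a relative connection $\nabla$, meromorphic along the $p_i$, satisfying the following condition. Étale locally on $S$, the completion of $E$ along $p_i$ has a filtered isomorphism with $V^{\ge0}$ under which
$$\nabla_{z\partial_z}=\delta_0+B,\qquad B\in\mathfrak g^{>0}.$$
Such an isomorphism is an *adapted frame*. Stability means parabolic slope stability with respect to $\nabla$-invariant subbundles.

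The residue theorem gives $\deg E=d$. Put
$$\operatorname{Irr}_i=\sum_{x,y\in\tilde A_i}n_xn_y\kappa_{xy},\qquad d_\nu=2+r^2(2g-2+n)+\sum_i\operatorname{Irr}_i-\sum_a n_a^2 .$$

### 1.3 New results

**Theorem A.** *For every $\nu$, stable $\nu$-connections have a coarse moduli scheme $M$. It is quasi-projective and smooth over $T$, its nonempty fibres have pure dimension $d_\nu$, and it carries an algebraic relative symplectic form $\omega$. At every point of $M$, the Hukuhara–Turrittin exponents are exactly the $dq_{(a,\zeta)}+\lambda_a\,dz/z$, with multiplicities $n_a$.*

By Lemma 3 below, every irreducible meromorphic connection on a curve occurs in some $M$. For generic unramified or generic ramified poles of orders $m_i$, the number $d_\nu$ equals $2r^2(g-1)+2+r(r-1)\sum m_i$, as in [IS, IK].

Fix $t_0\in T$. In §4 we recall the affine wild character variety $\mathcal R_\nu$ and the moduli space $M_B$ of stable flagged Stokes data at $t_0$.

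**Theorem B.** *Let $\nu$ be any formal type with constant $\lambda_a$.*

1. *Over a small ball $T'\ni t_0$, taking Stokes data gives a biholomorphism $M|_{T'}\cong M_B\times T'$.*
2. *The slices $\{y\}\times T'$ are the local leaves of an algebraic integrable Ehresmann connection on $M\to T$, which preserves $\omega$.*
3. *This connection has the geometric Painlevé property: every path in $T$ lifts horizontally, from any initial point.*

Call the weights *generic* if every semistable $\nu$-connection over $t_0$ is stable. If all $n_a=1$, this holds for $\alpha$ outside finitely many hyperplanes, by (4.2).

**Theorem C.** *For generic weights, the Riemann–Hilbert map $\mathrm{RH}:M_{t_0}\to\mathcal R_\nu$ is proper. Suppose also that all $n_a=1$.*

1. *$\mathrm{RH}$ has connected fibres and is bimeromorphic onto a union of connected components of $\mathcal R_\nu$.*
2. *$\mathrm{RH}$ is surjective if $M_{t_0}\neq\emptyset$ and, at some $p_i$, all nonzero $\kappa_{xy}$ are at least $1$. The last condition holds whenever some $p_i$ is unramified.*

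**Corollary D.** *Consider the moduli spaces of [IS] with distinct leading coefficients at the irregular poles. Their isomonodromy system has the geometric Painlevé property for all residues, with no simplicity assumption. If the weights are generic and the moduli space is nonempty, the Riemann–Hilbert map is proper, surjective and bimeromorphic.*

For special exponents, $M$ replaces the space of [IS] and does not in general coincide with it. I do not prove surjectivity in Theorem C when every $p_i$ has some $\kappa_{xy}\in(0,1)$.

The definition above is modelled on good filtered flat bundles [Mo] and on the lattice chains of [BS]. Lemma 3 adapts the Levelt–Simpson correspondence [S1]. The deformation theory follows [IS]. The $C^\infty$ arguments follow ideas of Atiyah–Bott, Malgrange and Boalch [B1].

## 2. Local algebra

Fix $p_i$. Every element of $\mathfrak g$ is a formal sum of homogeneous elements, with degrees in a fixed discrete subgroup of $\mathbb Q$. The form $\operatorname{res}\operatorname{tr}(XX')\,dz/z$ pairs degrees $s$ and $-s$ perfectly.

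**Lemma 1.** *There is an orthogonal decomposition $\mathfrak g=\bigoplus_{\kappa\ge0}\mathfrak g_\kappa$ into graded $R((z))$-submodules, defined over $\mathbb C$, with $\operatorname{rank}\mathfrak g_\kappa=\sum_{\kappa_{xy}=\kappa}n_xn_y$. It has these properties.*

(a) *For $\kappa>0$, the map $\operatorname{ad}\delta_0:\mathfrak g_\kappa^{\ge s}\to\mathfrak g_\kappa^{\ge s-\kappa}$ is bijective.*

(b) *$\mathfrak g_0$ is topologically spanned by the $z^kX_{ab}$, where $a,b$ lie in one class $I$, $k\in\rho_I^{-1}\mathbb Z$, and $X_{ab}:R^{n_b}\to R^{n_a}$. This element has degree $k+\alpha_a-\alpha_b$, and $\operatorname{ad}\delta_0$ multiplies it by $k+\lambda_a-\lambda_b$. The degree zero part of $\mathfrak g_0$ is $\bigoplus_a\mathfrak{gl}_{n_a}$, and $\operatorname{ad}\delta_0$ kills it.*

(c) *For a derivation $\xi$ of $R$, the map $\operatorname{ad}\xi(Q)$ kills $\mathfrak g_0$ and sends $\mathfrak g_\kappa^{\ge s}$ into $\mathfrak g_\kappa^{\ge s-\kappa}$.*

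*Proof.* Let $w^l=z$, where every $\rho_a$ divides $l$. The embeddings $z^{1/\rho_a}\mapsto\zeta w^{l/\rho_a}$ give a degree-preserving isomorphism
$$V\otimes R((w))\cong\bigoplus_{x\in\tilde A_i}R((w))^{n_x}.$$
On the $(x,y)$ block of $\mathfrak g\otimes R((w))$, with $x=(a,\zeta)$ and $y=(b,\zeta')$, we have
$$\operatorname{ad}\delta_0=\vartheta+\vartheta(q_x-q_y)+\lambda_a-\lambda_b,\qquad \operatorname{ad}\xi(Q)=\xi(q_x-q_y).$$
If $\kappa_{xy}=\kappa>0$, the first operator is a unit times $z^{-\kappa}$ plus operators of higher degree. It therefore has the bijectivity stated in (a). The second operator has pole order at most $\kappa$.

The Galois group $\mu_l$ permutes the blocks, preserving degrees and the numbers $\kappa_{xy}$. Define $\mathfrak g_\kappa$ as the invariants in the sum of the blocks with $\kappa_{xy}=\kappa$. This gives (a), (c), the ranks and orthogonality.

By (A2), $\mathfrak g_0$ is the sum over classes $I$ of the $R((z^{1/\rho_I}))$-linear endomorphisms of the $I$-part of $V$. The weights in a class are distinct modulo $\rho_I^{-1}\mathbb Z$. This gives (b). ∎

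Define
$$\mathfrak a=\{X\in\mathfrak g^{\ge0}:[\delta_0,X]\in\mathfrak g^{>0}\}.$$
By Lemma 1,
$$\mathfrak a=\mathfrak g_0^{\ge0}\oplus\bigoplus_{\kappa>0}\mathfrak g_\kappa^{>\kappa},\qquad \mathfrak a^\perp=\mathfrak g_0^{>0}\oplus\bigoplus_{\kappa>0}\mathfrak g_\kappa^{\ge-\kappa}.\tag{2.1}$$
So $\mathfrak a$ is a lattice defined over $\mathbb C$. By the Leibniz rule it is a subalgebra, and its unit group is $H=\mathfrak a\cap(\mathfrak g^{\ge0})^\times$. A filtered change of frame $u$ adds $u^{-1}[\delta_0,u]$ to $\delta_0+B$, modulo $\mathfrak g^{>0}$. Hence **the adapted frames form an $H$-torsor**.

For $B\in\mathfrak g^{>0}$, the operator $\operatorname{ad}(\delta_0+B)$ maps $\mathfrak a$ to $\mathfrak g^{>0}$ and $\mathfrak g^{\ge0}$ to $\mathfrak a^\perp$. The induced map on quotients is independent of $B$, and by Lemma 1(a) it is a bijection
$$\mathfrak g^{\ge0}/\mathfrak a\ \xrightarrow{\ \sim\ }\ \mathfrak a^\perp/\mathfrak g^{>0}.\tag{2.2}$$

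For the rest of this section take $R=\mathbb C$. Put $\mathfrak n=\{N\in\mathfrak g^{>0}:[\delta_0,N]=0\}$.

**Lemma 2.** *Every $\delta_0+B$ with $B\in\mathfrak g^{>0}$ is conjugate under $1+\mathfrak g^{>0}$ to a normal form $\delta_0+N$ with $N\in\mathfrak n$.*

*Proof.* Suppose the operator is $\delta_0+N+B'$, with $N\in\mathfrak n$, $B'\in\mathfrak g^{\ge s}$ and $s>0$. By Lemma 1 we can write $B'=N'+[\delta_0,X]$ with $N'\in\mathfrak n$ and $N',X\in\mathfrak g^{\ge s}$. Conjugation by $1+X$ gives $\delta_0+N+N'$ modulo $\mathfrak g^{>s}$. The degrees are discrete, so iteration converges. ∎

Put
$$\beta_a=\alpha_a-\operatorname{Re}\lambda_a,\qquad \eta_a=\exp(-2\pi\sqrt{-1}\,\rho_a\lambda_a).$$
Order each class so that $a<b$ implies $\beta_a\ge\beta_b$. If $a\ne b$ lie in one class and $\eta_a=\eta_b$, then $\beta_a\ne\beta_b$ by (A2).

By Lemma 1, $\mathfrak n$ consists of the elements $N=z^{-\Lambda}N_0z^{\Lambda}$, where $N_0$ is constant and its $(a,b)$ block vanishes unless $a<b$ lie in one class and $\eta_a=\eta_b$. The solutions of $\delta_0+N$ with exponential factor $q_I$ are
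$$e^{-q_I}z^{-\Lambda}z^{-N_0}v,\qquad v\in W_I:=\bigoplus_{a\in I}\mathbb C^{n_a}.\tag{2.3}$$
Their continuations around $z=0$ span all solutions. Since $N_0$ is nilpotent, this proves the last assertion of Theorem A. The monodromy of (2.3) after $\rho_I$ turns is
$$h_I=\operatorname{diag}(\eta_a)\exp(-2\pi\sqrt{-1}\,\rho_IN_0).\tag{2.4}$$

By the formal classification [PS, Ch. 3], the functor $\widehat V\mapsto(W_I,h_I)_I$ is an equivalence. Its source consists of the connections over $\mathbb C((z))$ with exponential factors among the $q_x$, and its target of tuples of vector spaces with automorphisms.

A *$\nu$-flag* on $(W_I,h_I)$ is an increasing $h_I$-invariant filtration $(F_a)_{a\in I}$ such that $\operatorname{gr}_a$ has dimension $n_a$ and $h_I$ acts on it by the scalar $\eta_a$. A normal form has the standard flag $F_a=\bigoplus_{b\le a}\mathbb C^{n_b}$.

**Lemma 3.** *Filtrations on $\widehat V$ admitting an adapted frame correspond bijectively to tuples of $\nu$-flags on the $(W_I,h_I)$. The induced filtration on a subconnection with solution spaces $W'_I$ also admits an adapted frame, with multiplicities $n'_a=\dim\operatorname{gr}_aW'_I$.*

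*Proof.* An isomorphism of connections between two normal forms corresponds to constant matrices $f$ intertwining the $h_I$. Such an $f$ intertwines both Jordan factors in (2.4). So the isomorphism is $z^{-\Lambda}fz^{\Lambda}$, and $f_{ab}=0$ unless $\eta_a=\eta_b$. Its $(a,b)$ block has degree $\beta_a-\beta_b$. Thus it preserves the filtration exactly when $f$ preserves the standard flags. With Lemma 2, this gives a well-defined injection from filtrations to flags.

Given a $\nu$-flag, choose a complement to $F_{<a}$ in $F_a$ inside the generalised $\eta_a$-eigenspace of $h_I$. In bases of these complements, $h_I$ has the form (2.4). This proves surjectivity.

If $W'_I$ is invariant, choose each complement to contain a complement to $W'_I\cap F_{<a}$ in $W'_I\cap F_a$. With suitable bases the subconnection is then a coordinate submodule of the normal form, of multiplicities $n'_a$. ∎

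In a holomorphic family of $\nu$-flags these bases can locally be chosen holomorphically, because the generalised eigenprojections are fixed polynomials in $h_I$.

## 3. Proof of Theorem A

### 3.1 Existence

Choose $m\geq1$ bounding the pole order of every $\nu$-connection. Consider all stable pairs consisting of a parabolic bundle with our degree, weights and multiplicities, and a connection with poles of order at most $m$ at the $p_i$.

We use the following known result. These pairs have a moduli scheme $M^{\rm all}$, quasi-projective over $T$, which represents the étale sheafification of their functor. It is an open part of the moduli of parabolic $\Lambda^1_D$-triples of [IIS, Theorem 5.1]; see the proof of [IS, Theorem 2.1]. Since it is a quotient of a Quot-type scheme, holomorphic families induce holomorphic maps to it [S2, §5].

Adaptedness depends only on the frame modulo $z^m$. Let $H_m$ be the unit group of the finite-dimensional algebra $\mathfrak a/z^m\operatorname{End}(V^{\ge0})$. It is a smooth algebraic group.

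Given a family of stable pairs over $S$, the adapted frames modulo $z^m$ form a closed subscheme of the scheme of filtered frames. By §2, its quotient by the product of the groups $H_m$ represents the subfunctor of $S$ on which the family is a $\nu$-connection. Thus $M\to M^{\rm all}$ is a representable monomorphism of finite type. It is quasi-affine by Zariski's main theorem, so $M$ is a quasi-projective $T$-scheme.

### 3.2 Duality, smoothness and dimension

Let $(E,\nabla)$ be a stable $\nu$-connection on a fibre $C$. Define complexes $K\subset K'$ that equal $[\mathcal End\,E\to\mathcal End\,E\otimes\Omega_C]$ away from the $p_i$, with differential $\operatorname{ad}\nabla$. At $p_i$, in an adapted frame, put
$$K=[\mathfrak a\to\mathfrak g^{>0}\,dz/z],\qquad K'=[\mathfrak g^{\ge0}\to\mathfrak a^\perp dz/z].$$
These lattices are $H$-invariant, so the complexes are well defined.

By (2.2), the inclusion $K\to K'$ is a quasi-isomorphism. The terms of $K'$ are the Serre duals of those of $K$, in reverse order. Serre duality and the five lemma therefore give a perfect pairing
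$$\mathbb H^j(K)\times\mathbb H^{2-j}(K)\to\mathbb H^2(\Omega_C^\bullet)=\mathbb C,\tag{3.1}$$
defined by cup product and trace. Stability gives $\mathbb H^0(K)=\mathbb C$. Hence $\operatorname{tr}:\mathbb H^2(K)\to\mathbb H^2(\Omega_C^\bullet)$ is an isomorphism.

Across a small extension $R'\to R$ of Artin local rings over $T$, a $\nu$-connection lifts locally on $C$: lift $B$ in an adapted frame. Infinitesimal changes of adapted frame lie in $K^0$, and changes of connection lie in $K^1$. The Čech construction of [IS, Propositions 2.1, 2.2] therefore gives relative tangent space $\mathbb H^1(K)$ and obstructions in $\mathbb H^2(K)$.

The trace of the obstruction is the obstruction to lifting $(\det E,\operatorname{tr}\nabla)$ with its prescribed polar parts. The line bundle lifts. The obstruction to giving the lift a connection with those polar parts is its degree plus the sum of the residues, in $H^1(\Omega_{\mathcal C_{R'}/R'})=R'$. This is zero by (A3). Since holomorphic one-forms lift, the connection can be chosen to extend the given one. So all obstructions vanish, and $M\to T$ is smooth.

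By Riemann–Roch and (2.1),
$$\dim\mathbb H^1(K)=2+r^2(2g-2+n)-\sum_an_a^2+\sum_i\sum_{\kappa>0}\dim\big(\mathfrak g_\kappa^{>0}/\mathfrak g_\kappa^{>\kappa}\big).$$
By Lemma 1(a), all the quotients $\mathfrak g_\kappa^{>j\kappa}/\mathfrak g_\kappa^{>(j+1)\kappa}$ have the same dimension. Also $\mathfrak g_\kappa^{>k\kappa}=z^{k\kappa}\mathfrak g_\kappa^{>0}$ when $k\kappa\in\mathbb Z$. Their common dimension is therefore $\kappa\operatorname{rank}\mathfrak g_\kappa$, and $\dim\mathbb H^1(K)=d_\nu$.

### 3.3 The symplectic form

The pairing (3.1), applied to étale-local universal families, defines an algebraic nondegenerate relative two-form $\omega$. Since $M$ is reduced, it suffices to check closedness on fibres.

Take a polydisc $S\subset M_t$ with coordinates $s_j$. Identify the bundles $E_s$ with a single $C^\infty$ bundle, using holomorphic adapted frames near the $p_i$. We obtain flat connections $D=\bar\partial+\nabla$ on the punctured curve. The form $D_j=\partial D/\partial s_j$ is a Dolbeault representative of the class of $\partial/\partial s_j$ in $\mathbb H^1(K)$. Up to a universal constant,
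$$\omega_{jk}=\int_C\operatorname{tr}(D_j\wedge D_k).\tag{3.2}$$
Near each $p_i$ both forms have type $(1,0)$, so the integrand vanishes there. We may differentiate under the integral. The terms of $d\omega$ cancel in pairs, because $\partial_jD_k=\partial_kD_j$ and the pairing is alternating. This proves Theorem A. ∎

## 4. Stokes data

From now on the $\lambda_a$ are constant. All varieties of Stokes data carry their reduced structure.

### 4.1 The classical correspondence

Work over $t_0$. At $p_i$, grade $\mathbb C^r=\bigoplus_qW_q$ by the distinct functions $q_x$, with their total multiplicities. Let $G_i=\prod_q\mathrm{GL}(W_q)$. Let $\mathsf H_i$ be the $G_i$-coset of maps sending each $W_{q(z)}$ onto $W_{q(e^{2\pi\sqrt{-1}}z)}$. For $h_i\in\mathsf H_i$, put $W_I=W_{q_I}$ and $h_I=h_i^{\rho_I}|_{W_I}$.

A direction is *singular for $(q,q')$* if the leading term of $q'-q$ is negative real along it. List the singular directions $\phi_1<\dots<\phi_s$ in an interval of length $2\pi$ with nonsingular endpoints. Let $\mathfrak u_j=\bigoplus\operatorname{Hom}(W_{q'},W_q)$, summed over the pairs singular at $\phi_j$. This is a nilpotent algebra, and $\sum_j\dim\mathfrak u_j=\operatorname{Irr}_i$.

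Let $\mathrm{Rep}$ be the variety of tuples $\gamma_1,\dots,\gamma_{2g},C_i\in\mathrm{GL}_r$, $h_i\in\mathsf H_i$, $S_{i,j}\in1+\mathfrak u_{i,j}$ satisfying
$$\prod_{k=1}^g[\gamma_{2k-1},\gamma_{2k}]\ \prod_{i=1}^n C_i^{-1}h_iS_{i,s_i}\cdots S_{i,1}C_i=1.\tag{4.1}$$
The group $G=\mathrm{GL}_r\times\prod_iG_i$ acts by change of bases. A *subrepresentation* is a $\gamma$-invariant subspace $W'\subset\mathbb C^r$ such that each $C_iW'$ is graded and invariant under $h_i$ and the $S_{i,j}$.

We use the classical irregular Riemann–Hilbert theorem ([LR], [PS, Ch. 9], [B3]) in the following form.

> Take a meromorphic connection with these exponential factors and multiplicities, and a graded formal fundamental solution at $p_i$, with formal monodromy $h_i$. There are unique fundamental solutions $\Phi_0,\dots,\Phi_s$, asymptotic to it near the successive closed arcs between singular directions, such that $\Phi_{j-1}=\Phi_jS_{i,j}$ with $S_{i,j}\in1+\mathfrak u_{i,j}$, and $\Phi_s(e^{2\pi\sqrt{-1}}z)=\Phi_0(z)h_i$. Together with the monodromy and the links $C_i$, these data give an equivalence between the groupoid of such connections and the action groupoid of $G$ on $\mathrm{Rep}$. Subconnections correspond to subrepresentations.

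### 4.2 Flags and stability

Let $Y$ be the variety of tuples in $\mathrm{Rep}$ with a $\nu$-flag on each $W_I$. It is projective over $\mathrm{Rep}$. Define $\mathcal R_\nu$ as its image in $\mathrm{Rep}/\!/G$, which is closed. If all $n_a=1$, this is the locus where each $h_I$ has eigenvalues $(\eta_a)_{a\in I}$.

Let $E'$ be an invariant subbundle of a $\nu$-connection, with subrepresentation $W'$. By Lemma 3, its parabolic weights are $\alpha_a+k/\rho_a$, for $0\le k<\rho_a$, each with multiplicity $n'_a=\dim\operatorname{gr}_aW'_I$. Its degree is given by (A3) with $n'$ in place of $n$. Adding, and taking real parts,
$$\operatorname{pardeg}E'=\sum_a\rho_a\beta_an'_a.\tag{4.2}$$
Define the slope of $W'$ as the right side divided by $\dim W'$, and let $Y^s\subset Y$ be the open stable locus. Then §4.1 and Lemma 3 give a bijection
$$M_{t_0}(\mathbb C)\longrightarrow Y^s/G.\tag{4.3}$$

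The quotient is constructed as in [Y, HS]. Choose rational $\beta'$ close to $\beta$ and strictly decreasing on each class. Only finitely many vectors $n'$ occur, so we may assume that all strict slope inequalities for $\beta$ persist for $\beta'$. Adding a constant to the weights at $p_1$, arrange $\sum\rho_a\beta'_an_a=0$.

The $\mathbb Q$-line bundle $\bigotimes_a(\det\operatorname{gr}_a)^{-\rho_a\beta'_a}$ is ample on $Y$. A one-parameter subgroup has a limit at a tuple exactly when its weight filtration consists of subrepresentations. Its Mumford weight is then minus the sum of their $\beta'$-degrees. By the Hilbert–Mumford criterion over an affine base [K, GHH], GIT (semi)stability equals $\beta'$-slope (semi)stability.

Thus $Y^s$ lies in the GIT stable locus. Its stabilisers are the scalars, so it is a principal $G/\mathbb C^*$-bundle over a quasi-projective variety $M_B$. For generic weights $Y^s$ is the whole GIT semistable locus, and then
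$$M_B\to\mathcal R_\nu\quad\text{is projective.}\tag{4.4}$$

The pairs consisting of $h_i$ and its $\nu$-flags form a smooth variety of dimension $\dim G_i-\sum_{a\in A_i}n_a^2$, on which $\det h_i$ is constant. So if $Y$ is nonempty, (4.1) imposes at most $r^2-1$ equations. Counting the variables and subtracting $\dim G-1$, we find that
$$\text{every irreducible component of }M_B\text{ has dimension at least }d_\nu.\tag{4.5}$$

### 4.3 Varying the base point

**Lemma 4.** *Let $\mathfrak u\subset\operatorname{End}(\bigoplus W_q)$ be a nilpotent subalgebra which is the sum of its intersections with the blocks. Partition the blocks, giving $\mathfrak u=\bigoplus\mathfrak u^{(j)}$. Then the product map $\prod_j(1+\mathfrak u^{(j)})\to1+\mathfrak u$ is an isomorphism of varieties, in any order.*

*Proof.* Each power $\mathfrak u^k$ is also a sum of its blocks. So the factors can be found uniquely and polynomially modulo $\mathfrak u^k$, by induction on $k$. ∎

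Choose small disjoint closed arcs $J_j$ centred at the $\phi_j$. By (A1), there is a ball $T'\ni t_0$ on which the following hold.

* If $(q,q')$ is singular at $\phi_j$, the leading term of $q'-q$ has negative real part over $J_j$.
* Every singular direction at $t\in T'$ is interior to some $J_j$. The pairs singular at $\phi_j$ are partitioned among the singular directions in $J_j$.

By Lemma 4, multiplying the Stokes factors within each $J_j$ identifies $Y(t)$ with $Y(t_0)$, equivariantly. This is the standard isomonodromy identification [B2, BDR]. It preserves subrepresentations: apply Lemma 4 to the subalgebra of $\mathfrak u_j$ preserving a given graded subspace. Hence it preserves stability. Inverting (4.3) for each $t$ gives a bijection
$$\Psi:M_B\times T'\to M|_{T'}.$$

## 5. Proof of Theorem B

### 5.1 An algebraic horizontal distribution

Take a family of stable $\nu$-connections over a smooth $S\to T$, and a vector field $\xi$ on $S$. A *lift of $\xi$* on an open subset of $\mathcal C_S$ is a first-order operator $L$ on $E(*\sum p_i)$ whose symbol is a vector field $\tilde\xi$ projecting to $\xi$. Near $p_i$ we require $\tilde\xi(z)=0$ and, in an adapted frame,
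$$L=\xi+\xi(Q)+X,\qquad X\in\mathfrak g^{\ge0}.\tag{5.1}$$
This condition is independent of the frame, because $[\xi(Q),\mathfrak a]\subset\mathfrak g^{>0}$ by Lemma 1(c) and (2.1).

Locally on $S$, cover $\mathcal C_S$ by open sets so that each $p_i$ meets only one of them, and choose lifts $L_j$. Put
$$u_{jk}=L_j-L_k-\nabla_{\tilde\xi_j-\tilde\xi_k},\qquad c_j=[L_j,\nabla],$$
where $L_j$ acts on relative forms through the Lie derivative. Both expressions are $\mathcal O$-linear. Cartan's formula gives $[\nabla_v,\nabla]=0$ for $v$ tangent to the curves, so $c_k-c_j=[\nabla,u_{jk}]$. Near $p_i$,
$$[L,\delta_0+B]=\xi(B)+[\xi(Q),B]+[X,\delta_0+B]\in\mathfrak a^\perp .$$
So $(u,c)$ is a cocycle in $K'$. Other choices change it by a coboundary.

Its class $\theta(\xi)$ is linear in $\xi$, and the construction commutes with pullback and analytification. We obtain an algebraic bundle map
$$\theta:TM\to R^1\pi_*K'\cong T_{M/T}.$$
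If $\xi$ is vertical over $T$, take $L_j$ to be differentiation in local frames. Then $(u,c)$ is the Kodaira–Spencer cocycle. So $\theta$ is the identity on $T_{M/T}$, and $\ker\theta$ is an algebraic Ehresmann connection.

If $\nabla$ extends to a flat connection on the total space whose $S$-components satisfy (5.1), we can take $L_j=\nabla_{\tilde\xi_j}$. The cocycle then vanishes, so the family is tangent to $\ker\theta$.

### 5.2 Local gluing

Fix $p_i$ and a small disc $\Delta$. The space $\mathfrak n$ is independent of $t$. Consider the manifold
$$\Sigma=\mathfrak n\times\prod_j(1+\mathfrak u_j)\times T'.$$
On $\Delta\times\Sigma$, the convergent version of $V^{\ge0}$ has the connection
$$\nabla^N=d+dQ+(\Lambda+N)\,dz/z,$$
where $d$ is the differential along $\Delta\times T'$. It is flat, since $N$ commutes with $Q$. Let $\Phi$ be its fundamental solution formed from (2.3) and its first $\rho_I-1$ continuations, for all $I$. Its formal monodromy $h$ is independent of $t$.

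**Lemma 5.** *There is a holomorphic bundle on $\Delta\times\Sigma$ with a flat meromorphic connection along $\Delta\times T'$, and a formal isomorphism with $\nabla^N$ along $z=0$. It has sectorial fundamental solutions, holomorphic on $\Sigma$ and horizontal along $T'$, whose Stokes factors are the given $S_j$, under the identification of §4.3.*

*Proof.* On the sector over $J_j$, put $\sigma_j=\Phi S_j\Phi^{-1}$. This is a horizontal automorphism. By the choice of $J_j$, the matrix $\sigma_j-1$ and all its derivatives vanish to infinite order at $z=0$, locally uniformly on $\Sigma$.

Choose a smooth function $\chi_j(\arg z)$ equal to $0$ near the beginning of $J_j$ and $1$ near its end. The matrix $g_j=1+\chi_j(\sigma_j-1)$ is unipotent. Let $D^N=\nabla^N+\bar\partial$, with $\bar\partial$ taken in all variables. Define $D=g_jD^Ng_j^{-1}$ over $J_j$, and $D=D^N$ elsewhere. Over $J_j$,
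$$D-D^N=-d\chi_j\,(\sigma_j-1)g_j^{-1}.$$
So $D-D^N$ extends to a smooth form on $\Delta\times\Sigma$ that vanishes to infinite order along $z=0$.

The operator $D$ is integrable for $z\ne0$. Hence $D^{0,1}$ is integrable everywhere, and it defines a holomorphic bundle by the Koszul–Malgrange theorem.

Let $\Xi$ be a local holomorphic frame, viewed as a smooth matrix. Then $\bar\partial\Xi$ vanishes to infinite order along $z=0$. So the Taylor series $\widehat\Xi$ involves no $\bar z$ and has coefficients holomorphic on $\Sigma$. The connection matrix in the frame $\Xi$ is holomorphic off $z=0$ and of moderate growth, so it is meromorphic. Its Laurent expansion is the transform of $\nabla^N$ by $\widehat\Xi$. This gives the formal isomorphism.

Between $J_j$ and $J_{j+1}$, put $\Phi_j=\Phi$. Over $J_j$, the solution $\Phi_{j-1}$ continues as $g_j\Phi$, and $\Phi_j$ continues as $g_j\sigma_j^{-1}\Phi$. Both are asymptotic to the formal solution, and $\Phi_{j-1}=\Phi_jS_j$.

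For any $t\in T'$, factor $S_j$ as in §4.3. The partial products give intermediate solutions with the same asymptotics over $J_j$. By the uniqueness in §4.1, the factors of $S_j$ are the Stokes factors at $t$. ∎

### 5.3 The map Ψ is biholomorphic

Let $S\subset M_B$ be a small open set, and choose a holomorphic section $S\to Y^s$. By the remark after Lemma 3, a holomorphic change of bases makes each $h_i$ and its flags those of a normal form. This gives holomorphic maps $S\times T'\to\Sigma_i$. Pull back the bundles of Lemma 5.

The punctured family of curves is topologically trivial over $T'$. Relation (4.1) therefore gives a flat bundle on it, depending holomorphically on $S$. Its monodromy around $p_i$ agrees, through $C_i$, with that of the local solution $\Phi_0$. Glue the bundles along the punctured discs, and take the parabolic structure from the formal frames. We obtain a holomorphic family of $\nu$-connections whose member at $b\in S\times T'$ is $\Psi(b)$. Its connection extends flatly along $T'$ and satisfies (5.1).

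This family defines a holomorphic map $f:S\times T'\to M^{\rm all}$. Since $M\to M^{\rm all}$ is a monomorphism of finite type, the germ of $M$ at $\Psi(b)$ is a closed subgerm of $M^{\rm all}$. On each infinitesimal neighbourhood of $b$, the family is an algebraic $\nu$-connection by GAGA. So $f$ maps each such neighbourhood into the subgerm. By Krull's intersection theorem, $f$ factors through the subgerm near $b$. Thus $\Psi$ is holomorphic.

Injectivity of $\Psi$ and (4.5) show that $M_B$ has pure dimension $d_\nu$. A bijective holomorphic map from a reduced pure-dimensional space to a manifold of the same dimension is biholomorphic. Indeed, it is open, and its continuous inverse is holomorphic by the Riemann extension theorem. This proves (1), and shows that $M_B$ is smooth.

By §5.1, the slices $\Psi(\{y\}\times T')$ are integral manifolds of $\ker\theta$. So $\ker\theta$ is integrable and is trivialised over all of $T'$. Covering a path by finitely many such balls proves (3).

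### 5.4 Invariance of ω

Trivialise the curves smoothly over $T'$, preserving the $z_i$ near the $p_i$. Trivialise the bundles over $S\times T'$ as in §3.3. For a coordinate $t$ on $T'$, write the covariant derivative as $\partial_t+\psi$.

Flatness gives $\partial_tD=D\psi$ and $D(D_j)=0$. With $\psi_j=\partial\psi/\partial s_j$, we get $\partial_tD_j=D\psi_j+[D_j,\psi]$. Therefore
$$\partial_t\operatorname{tr}(D_j\wedge D_k)=d\operatorname{tr}(\psi_jD_k-\psi_kD_j).$$
Near $p_i$ we have $\psi_j\in\mathfrak g^{\ge0}$ by (5.1), and $D_k\in\mathfrak g^{>0}dz/z$. So the one-form on the right has no pole. By Stokes' theorem and (3.2), $\partial_t\omega_{jk}=0$. This proves Theorem B. ∎

## 6. Proof of Theorem C

By Theorem B, $\mathrm{RH}$ is identified with the algebraic map $M_B\to\mathcal R_\nu$. It is proper by (4.4). Assume from now on that all $n_a=1$ and $M_B\ne\emptyset$.

We use [BY, Theorem 1]: *$\mathrm{Rep}/\mathrm{GL}_r$ is a smooth twisted quasi-Hamiltonian $\prod G_i$-space, with moment map $(h_i^{-1})_i$.* Since $\mathrm{GL}_r$ acts freely, $\mathrm{Rep}$ is smooth and $\mathcal R=\mathrm{Rep}/\!/G$ is normal.

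The corank of a quasi-Hamiltonian moment map is the dimension of the stabiliser. So at irreducible tuples, the map from $\mathrm{Rep}$ to $\mathsf H^1=\{(h_i):\prod\det h_i=1\}$ is smooth.

### Step 1. Let the eigenvalues vary

Write $\eta^0$ for our tuple $(\eta_a)$. By (4.1), the ordered eigenvalues of the $h_I$ lie in the irreducible variety
$$\mathbb T=\{\eta\in(\mathbb C^*)^A:\textstyle\prod\eta_a=\epsilon\},$$
for a fixed sign $\epsilon$. Let $\mathfrak S=\prod_I\operatorname{Sym}(I)$ and $\mathcal R^+=\mathcal R\times_{\mathbb T/\mathfrak S}\mathbb T$. The fibre of $\mathcal R^+$ over $\eta^0$ is $\mathcal R_\nu$.

Choose $\beta'$ in §4.2 so that no proper nonempty subsum of $\sum\rho_a\beta'_a$ vanishes. Let $M^+$ be the GIT quotient of the variety of tuples with complete $h_I$-invariant flags and arbitrary eigenvalues. It is projective over $\mathcal R^+$, and its fibre over $\eta^0$ is $M_B$.

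The count giving (4.5), now with $r^2$ equations, shows that every component of $M^+$ has dimension at least $d_\nu+\dim\mathbb T$. Since $\dim M_B=d_\nu$, every component meeting $M_B$ has exactly this dimension and dominates $\mathbb T$.

Take determinants in (4.1) on a proper nonzero subrepresentation. This shows that a reducible tuple satisfies
$$\prod_{a\in A'}\eta_a=\pm1\quad\text{for some }\emptyset\ne A'\subsetneq A.\tag{6.1}$$
Over a general $\eta$, all tuples are therefore irreducible and the flags are determined by the eigenvalues. So $M^+\to\mathcal R^+$ is an isomorphism over a dense open subset of $\mathbb T$.

Let $M'$ and $\mathcal R'$ be the normalisations of the unions of the components of $M^+$ and $\mathcal R^+$ that dominate $\mathbb T$. Then $M'\to\mathcal R'$ is projective and birational. It is surjective with connected fibres, by Zariski's main theorem. Also, $M'_{\eta^0}\to M_B$ is surjective.

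Let $\mathcal R_1$ be the union of the components of $\mathcal R$ that dominate $\mathbb T/\mathfrak S$. By normality it is open and closed in $\mathcal R$, and the finite birational map $\mathcal R'/\mathfrak S\to\mathcal R_1$ is an isomorphism. It follows that **the image of $M_B$ is $\mathcal R_\nu\cap\mathcal R_1$**. Every irreducible component of this image has dimension at least $d_\nu$, by the fibre dimension theorem.

### Step 2. The fibres are connected

First suppose $|A|\ge3$, or that no transposition in $\mathfrak S$ fixes $\eta^0$. It suffices to show that $\mathcal R'_{\eta^0}\to\mathcal R_\nu$ is injective. Two points with the same image differ by an element of the stabiliser of $\eta^0$, which is generated by transpositions. So we must show that a transposition $\tau=(a\,b)$ fixing $\eta^0$ fixes every $y\in\mathcal R'_{\eta^0}$.

The variety $\mathcal R^+$ is normal at irreducible tuples. Indeed, $\mathsf H^1\times_{\mathbb T/\mathfrak S}\mathbb T$ is finite and flat over a smooth variety, hence Cohen–Macaulay. It is smooth wherever all $h_I$ are regular, so it is smooth in codimension one and thus normal. Normality passes to smooth pullbacks and to quotients.

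Lift $y$ to $M'$, and take a component $Z$ of the divisor $\{\eta_a=\eta_b\}$ through the lift. Its fibre over $\eta^0$ has dimension at most $d_\nu$. So $Z$ dominates a component of $\{\eta_a=\eta_b\}\subset\mathbb T$.

If (6.1) held identically on that component, the indicator vectors would satisfy
$$\mathbf 1_{A'}=c\,\mathbf 1_A+c'(\mathbf 1_a-\mathbf 1_b)$$
with $c,c'\in\mathbb Q$. A third index forces $c\in\{0,1\}$. Then $c\pm c'\in\{0,1\}$ forces $c'=0$, a contradiction.

So a general point of $Z$ has an irreducible tuple. Its image in $\mathcal R^+$ is a normal point fixed by $\tau$, and hence its image in $\mathcal R'$ is fixed by $\tau$. The fixed locus is closed, so $\tau y=y$.

The remaining case is $A=I=\{a<b\}$ with $\eta^0_a=\eta^0_b$. Here $\dim W_I=2$ and a flag is an invariant line $\ell$. Stability says that $\ell\neq W'_I$ for every proper subrepresentation $W'$. Over an irreducible tuple the fibre is a point or $\mathbb P^1$.

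Over a sum $W_1\oplus W_2$ of irreducibles, the fibre is $Z_1\cup Z_2$, where $Z_j$ consists of the stable objects having $W_j$ as a subrepresentation. For such an object $h_I$ has two eigenlines, so it is scalar. The block triangular tuples with prescribed diagonal blocks and scalar $h_I$ form a vector space. Thus $Z_j$ is the image of an open subset of a vector space times $\mathbb P^1$, and is connected.

If $W_1\cong W_2$, then $Z_1=Z_2$. Otherwise both contain the direct sum with a general line $\ell$. So the fibre is connected.

### Step 3. Birationality

The irreducible components of the smooth variety $M_B$ are disjoint. Their images are closed, and they are disjoint because the fibres are connected. These images are therefore the irreducible components of $\mathcal R_\nu\cap\mathcal R_1$, which have dimension at least $d_\nu$.

So the map is generically finite on each component. Having connected fibres, it is birational onto its image. This proves (1).

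### Step 4. Surjectivity

Suppose all nonzero $\kappa_{xy}$ at $p_1$ are at least $1$. We show that $\mathrm{Rep}$ is irreducible. Then $\mathcal R_1=\mathcal R$, and (2) follows. The argument uses the decomposition by levels from [B2].

Call a morphism *elementary* if it is a composite of open embeddings and projections $Z\times\mathbb A^k\to Z$. This class is stable under products and base change. A nonempty variety that is elementary over an irreducible variety is irreducible. We claim that
$$G_1\times\prod_j(1+\mathfrak u_j)\to\mathrm{GL}_r,\qquad(h,S)\mapsto hS_s\cdots S_1\tag{6.2}$$
is elementary. We use induction on the number of functions $q$, without assuming that their set is Galois invariant. For one function, (6.2) is the identity.

Otherwise let $\kappa\ge1$ be the largest pole order of a difference. Group together the $q$ whose differences have order less than $\kappa$, and let $L$ be the corresponding block diagonal group. Write $\mathfrak u_j=\mathfrak u'_j\oplus\mathfrak u''_j$, where $\mathfrak u'_j\subset\operatorname{Lie}L$ and $\mathfrak u''_j$ comes from the pairs of order $\kappa$.

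The group $L$ normalises each $\mathfrak u''_j$. By Lemma 4 and an invertible change of variables, the product in (6.2) becomes
$$(hS'_s\cdots S'_1)(S''_s\cdots S''_1).$$
The first factor is an elementary map to $L$, by induction.

Since $\kappa\geq1$, our interval of directions ends with two consecutive arcs of length $\pi/\kappa$. Over each arc, the $\mathfrak u''_j$ add up to the nilradical of a parabolic subalgebra with Levi factor $\operatorname{Lie}L$. Its blocks are ordered by a real linear functional of their $z^{-\kappa}$-coefficients, and the two arcs give opposite orders.

By Lemma 4 and the open embedding of the big cell $LU_+U_-$, the map $(l,S'')\mapsto lS''_s\cdots S''_1$ is an open embedding followed by a projection forgetting the remaining $S''_j$. This proves the claim.

The claim also holds with $G_1$ replaced by its coset $\mathsf H_1$. By (4.1), $\mathrm{Rep}$ is the base change of this map to the irreducible variety of all the other variables. So $\mathrm{Rep}$ is irreducible. This proves Theorem C. ∎

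## 7. Proof of Corollary D

Write the exponents of [IS] as $dq_a+\lambda_a\,dz/z$, so that $\rho_a=n_a=1$. At a simple pole their definition and ours coincide.

At a pole of order $m_i\ge2$, the leading coefficients are distinct. The polar part can then be diagonalised over any base, and it determines their flag. So their condition is our adaptedness condition with all weights at that pole equal to zero.

At such a pole every class is a singleton. By Lemma 1, the proof of Lemma 2 then works over any base ring, for any weights, and gives $N=0$. The formal connection thus splits canonically into lines. Changing the weights, or making elementary transformations along these lines, gives isomorphic moduli functors before stability is imposed.

An invariant subbundle is formally a sum of these lines. A line with weight $\alpha^{\rm IS}_a$ contributes $m_i\alpha_a^{\rm IS}$ to the parabolic degree of [IS]. Put $k_a=\lfloor m_i\alpha_a^{\rm IS}\rfloor$. By (4.2), their moduli space is our $M$ with weights $m_i\alpha_a^{\rm IS}-k_a$ and residues $\lambda_a-k_a$.

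Their parameter space $T^\circ_{\nu_{res}}$ satisfies (A1). On its dense simple locus, their foliation and ours are both defined by constancy of the Stokes data. So ours agrees everywhere with their algebraic extension [IS, Theorem 6.2].

Their target variety is $\mathcal R_\nu$. Here, at a resonant simple pole, one fixes the characteristic polynomial of the monodromy, as in [I1]. All poles are unramified, so Theorems B and C give the corollary. ∎

Nonemptiness cannot be dropped. Take $\mathbb P^1$, rank two, and a single pole with $q=\pm z^{-1}$ and zero residues. Then $d_\nu=-2$, so $M$ is empty, while the direct sum of the two rank one connections is a point of $\mathcal R_\nu$.
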